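\documentclass[12pt,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\newtheorem*{notation}{Notation and Terminology}
\numberwithin{equation}{section}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Pic}{Pic}
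\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Dense orbits on surfaces]
{Self-maps of surfaces: a short proof of the existence of infinitely many dense orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jia, Xie and Zhang proved that a surjective endomorphism of a projective surface
with no non-constant invariant rational function has infinitely many disjoint
Zariski-dense orbits, and that every point of some nonempty adelic open set has a
dense orbit. We give a short proof which uses no classification of surfaces and
applies to every dominant rational self-map of a surface. The main step holds in
all dimensions: after iterating the map, the orbit closure of an adelic general
point is totally invariant on a fixed open set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, the ground field $\bk$ is algebraically closed of characteristic zero,
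and $\trdeg\bk$ is its transcendence degree over $\mathbb{Q}$. Varieties are
irreducible and may be singular. Our aim is a short proof of the following.

\begin{theorem}\label{thm:main}
Let $f\colon X\dashrightarrow X$ be a dominant rational self-map of a surface, for
instance a surjective endomorphism of a projective surface. Suppose that every
$f$-invariant rational function is constant. Let $U\subseteq X$ be a dense Zariski
open subset.
\begin{enumerate}[label=(\arabic*),wide=0pt,leftmargin=*]
\item If $\trdeg\bk<\infty$, there is a nonempty adelic open subset of $X(\bk)$ each
      of whose points has a forward orbit that is well-defined, contained in $U$ and
      Zariski-dense in $X$.
\item For arbitrary $\bk$, there are infinitely many pairwise disjoint forward orbits
      in $X(\bk)$ that are well-defined, contained in $U$ and Zariski-dense in $X$.
\end{enumerate}
\end{theorem}

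\begin{remark}
For surjective endomorphisms of projective surfaces, this is the dense orbit theorem
of Jia, Xie and Zhang \cite[Theorems 1.9 and 1.11]{JXZ}. They derive it from a
structure theorem for such endomorphisms \cite[Theorem 1.1]{JXZ}. We neither use nor
reprove that classification; see also Remark~\ref{rem:structure}.
\end{remark}

Theorem~\ref{thm:main} is the two-dimensional case of the next conjecture. The first
assertion is due to Medvedev--Scanlon \cite{MS} and Amerik--Bogomolov--Rovinsky
\cite{ABR}, and to S.-W.~Zhang \cite{Zha} for polarized endomorphisms. The second is
due to Xie \cite{Xie}.

\begin{conjecture}\label{conj}
A dominant rational self-map of a variety $X$ with no non-constant invariant rational
function has a well-defined Zariski-dense orbit in $X(\bk)$. If $\trdeg\bk<\infty$,
all points of some nonempty adelic open set have such orbits.
\end{conjecture}

\begin{setup}[\textbf{Adelic topology}]\label{adelic}
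Suppose $\trdeg\bk<\infty$. The adelic topology on the $\bk$-points of a variety $X$
is constructed in \cite[\S 3]{Xie}. We need only the following general properties,
which are established there and involve no dynamics.
\begin{enumerate}[label=(A\arabic*),wide=0pt,leftmargin=*]
\item\label{A1} Zariski open sets are adelic open, and morphisms are continuous.
\item\label{A2} A flat morphism sends adelic open sets to adelic open sets.
\item\label{A3} Finitely many nonempty adelic open subsets of $X(\bk)$ always have a
      common point.
\item\label{A4} Let $X$ be defined over a finitely generated field $K$ with
      $\overline K=\bk$. Let $\iota\colon\bk\hookrightarrow\Cp$ be an embedding and
      $D\subseteq X(\Cp)$ a nonempty $p$-adic open set. Then
      \[
      D^{\ad}\coloneqq\{x\in X(\bk):\iota(\sigma x)\in D
      \text{ for some }\sigma\in\Gal(\bk/K)\}
      \]
      is nonempty and adelic open. (This is the basic set $X_K(\iota|_K,D)$ of
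      \cite{Xie}.)
\end{enumerate}
\end{setup}

\begin{definition}
Let $g\colon X\dashrightarrow X$ be defined and \'etale on a dense open subset $V$.
An irreducible closed subset $Z\subseteq X$ is \emph{totally invariant on $V$} if
\[
(g|_V)^{-1}(Z)=Z\cap V\neq\emptyset .
\]
\end{definition}

The main step is the following result, in which the dimension is arbitrary. We write
$O_f(x)$ for the forward orbit of $x$.

\begin{theorem}\label{thm:total}
Suppose $\trdeg\bk<\infty$. Let $f$ be a dominant rational self-map of a variety $X$
of positive dimension, and $U\subseteq X$ a dense open subset. Then there are an
iterate $g=f^m$, dense open subsets $V,W\subseteq X$ such that $g$ restricts to a
finite \'etale morphism $V\to W$, and a nonempty adelic open set $A\subseteq X(\bk)$,
with the following property. For every $x\in A$, the orbit $O_f(x)$ is well-defined
and contained in $U$, and the Zariski closure of $O_g(x)$ is irreducible and totally
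invariant on $V$.
\end{theorem}

\begin{corollary}\label{cor:pol}
Suppose $\trdeg\bk<\infty$. Let $f$ be a surjective endomorphism of a projective
variety $X$ of positive dimension. Assume that $f$ is polarized, or that $\dim X=2$
and $\deg f>\delta_f$. Then the conclusion of Theorem~\ref{thm:main}(1) holds for
$(X,f)$.
\end{corollary}

The second case contains \cite[Theorem 1.12]{JXZ}. Disjoint orbits are supplied by
the next statement, a form of \cite[Proposition 1.10]{JXZ}, which we also reprove.

\begin{proposition}\label{prop:disjoint}
Let $\bk$, $X$, $f$, $U$ be as in Theorem~\ref{thm:total}. Let $G\subseteq X(\bk)$ be
the set of points whose $f$-orbit is well-defined, contained in $U$ and
Zariski-dense. If $G$ contains a nonempty adelic open set, then it contains
infinitely many pairwise disjoint $f$-orbits.
\end{proposition}

\par\noindent
\textbf{Ingredients of the proof.}
By the usual $p$-adic method, there is an iterate $g$ such that the $g$-orbit of an
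adelic general point has irreducible closure. Such a point $y$ lies in the orbit
closure of $g(y)$. On the other hand, \emph{all} preimages of an adelic general point
$x$ are adelic general (Lemma~\ref{lem:fibre}). So the orbit closure of $x$ contains
the whole fibre over $x$, and this forces it to be totally invariant. In the absence
of invariant functions there are only finitely many totally invariant curves, and
Theorem~\ref{thm:main}(1) follows.

This replaces the equivariant minimal model program, Nakayama's classification, the
ergodic theory behind repelling periodic points, the local study of good fixed
points, and the separate arguments for automorphisms, abelian surfaces and ruled
surfaces in \cite{JXZ,Xie}. Beyond textbook material we quote only \ref{adelic} and
Theorems~\ref{thm:cassels} and \ref{thm:frob}. All three are already used in
\cite{JXZ}.

\begin{remark}
We list the earlier work closest to ours.
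\begin{enumerate}[label=(\arabic*),wide=0pt,leftmargin=*]
\item Over uncountable fields, the first assertion of Conjecture~\ref{conj} goes back
      to Amerik and Campana \cite{AC}.
\item Xie \cite{Xie} proved the conjecture for endomorphisms of smooth projective
      surfaces, and \cite{JXZ} removed the smoothness. For results on rational maps
      obtained through heights, see \cite{MX} and its references.
\item For birational maps, invariant curves are automatically totally invariant on an
      open set. In that case our argument is essentially the known one; see
      \cite{BGT15} for automorphisms and \cite[\S 3]{Xie}.
\item Lemmas~\ref{lem:padic} and \ref{lem:cantat} are known, and are proved here for
      completeness. The first is the method of Bell--Ghioca--Tucker \cite{BGT10} and
      Amerik \cite{Ame} with Poonen's interpolation formula \cite{Poo}; it is used
      adelically in \cite[\S 3]{Xie}. The second is Cantat's theorem \cite{Can}, whose
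      proof follows Jouanolou and Ghys; see also \cite{BMT}.
\item The idea of placing a whole fibre in an orbit closure appears in Xu's recent
      work on hyper-K\"ahler fourfolds \cite[\S\S 1, 3]{Xu}. Xu uses Hilbert
      irreducibility to select a point whose fibre is a single Galois orbit, and
      interpolation to put one preimage, hence all, in the orbit closure. The closure
      is smooth at that point, so the map has full degree on it. This should also
      yield a dense orbit for polarized maps, for which we claim no priority.
      Theorem~\ref{thm:main} requires a whole adelic open set. We obtain it from
      Lemma~\ref{lem:fibre}, which needs neither Galois transitivity on the fibre nor
      the construction of a preimage. Hilbert's theorem enters only through
      \ref{A3}.
\end{enumerate}
\end{remark}

\section{Preliminaries}

This section fixes notation, states two quoted theorems, and proves two known lemmas.

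\begin{notation}
Let $f$ be a dominant rational self-map of a variety $X$.

\medskip\noindent
\begin{tabular}{p{5.5em}p{27em}}
$\bk(X)^f$ & the field of rational functions $\varphi$ with $\varphi\circ f=\varphi$\\
$O_f(x)$ & $\{f^n(x):n\ge0\}$; it is \emph{well-defined} if $f$ is defined at each
   $f^n(x)$, and this is understood when we write $O_f(x)\subseteq U$\\
$\deg f$ & the degree $[\bk(X):f^*\bk(X)]$\\
$\Cp$, $\Cp^\circ$ & the completion of $\overline{\mathbb{Q}}_p$ and its valuation ring\\
$\Lambda\langle s\rangle$ & the ring of power series in the variables $s$ whose
   coefficients lie in $\Lambda\subseteq\Cp$ and tend to $0$
\end{tabular}

\medskip\noindent
Suppose that $X$ is projective and $f$ is a morphism. Then $\delta_f$ is the spectral
radius of $f^*$ on the space $\N^1(X)$ of real Cartier divisors modulo numerical
equivalence. We call $f$ \emph{polarized} if $f^*H\sim qH$ with $H$ ample and $q>1$.
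\end{notation}

\begin{theorem}[Lech, Cassels \cite{Cas}]\label{thm:cassels}
A domain of characteristic zero which is finitely generated as a
$\mathbb{Z}$-algebra embeds in $\mathbb{Z}_p$ for some prime $p$.
\end{theorem}

\begin{theorem}[{Hrushovski; see \cite[Theorem 0.1]{Var}}]\label{thm:frob}
Let $Y$ be a geometrically irreducible variety over $\mathbb{F}_p$ with Frobenius map
$\Fr$. Let $Y'\subseteq Y$ be a nonempty open subscheme and $h\colon Y'\to Y$ a
dominant $\mathbb{F}_p$-morphism. Then $h(o)=\Fr^n(o)$ for some
$o\in Y'(\overline{\mathbb{F}}_p)$ and $n\ge1$.
\end{theorem}

Since $\Fr$ preserves $Y'$ and commutes with $h$, we get $h^i(o)=\Fr^{ni}(o)$ for all
$i$. So $o$ is periodic and its orbit lies in $Y'$.

\begin{lemma}[cf.~\cite{Ame,BGT10,Poo}]\label{lem:padic}
Let $\bk$, $X$, $f$, $U$ be as in Theorem~\ref{thm:total}. Then there are $K$ and
$\iota$ as in \ref{A4} with $f$ and $U$ defined over $K$, an iterate $g=f^m$, and
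infinitely many pairwise disjoint nonempty open sets
$D_1,D_2,\ldots\subseteq X(\Cp)$, such that for all $j$:
\begin{enumerate}[label=(\arabic*),wide=0pt,leftmargin=*]
\item $g(D_j)\subseteq D_j$;
\item if $x\in D_j^{\ad}$, then $O_f(x)\subseteq U$, the map $f$ is \'etale at every
      point of $O_f(x)$, and the Zariski closure of $O_g(x)$ is irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finitely generated field $K$ with $\overline K=\bk$ over which $X$, $f$, $U$
are defined. Shrinking $U$ over $K$, we may assume that it is smooth and affine. The
map $f$ restricts to an \'etale morphism $U'\to U$ on a dense open $U'\subseteq U$
defined over $K$. Spread these out over a finitely generated ring $R$ with fraction
field $K$. We get a smooth affine $R$-scheme $\cU$ with geometrically irreducible
fibres, an open subscheme $\cU'$ meeting every fibre, and an \'etale $R$-morphism
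$f\colon\cU'\to\cU$. Embed $R$ in $\mathbb{Z}_p$ by Theorem~\ref{thm:cassels}, and
extend this embedding to $\iota\colon\bk\hookrightarrow\Cp$. By
Theorem~\ref{thm:frob}, some $o\in\cU'(\overline{\mathbb{F}}_p)$ is periodic with
orbit in $\cU'$. Hence every point of $\cU(\Cp^\circ)$ reducing to $o$ has its
$f$-orbit in $U'$.

Let $\Lambda$ be the ring of integers of a finite unramified extension of
$\mathbb{Q}_p$ over whose residue field $o$ is rational. The completed local ring of
$\cU_\Lambda$ at $o$ is $S=\Lambda[[t_1,\dots,t_d]]$, where $d=\dim X$, and its
maximal ideal is $\mathfrak m=(p,t_1,\dots,t_d)$. By Hensel's lemma, the $t_i$
identify the open set of points reducing to $o$ with the open unit polydisc. An
iterate of $f$ fixing $o$ is \'etale there, so it induces a $\Lambda$-automorphism of
$S$. As $S/\mathfrak m^3$ is finite, a further iterate $g=f^m$ satisfies
$g^*t_i\equiv t_i \pmod{\mathfrak m^3}$ for all $i$.

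Put $t_i=ps_i$ and $T=\Lambda\langle s_1,\dots,s_d\rangle$. This substitution maps $S$
into $T$ and $\mathfrak m$ into $pT$. So on the polydisc $D=\{\max_i|s_i|\le1\}$ we
have
\begin{equation}\label{eq:close}
g(s)=s+p^2h(s),\qquad h\in T^d .
\end{equation}
In particular $g$ preserves each fibre of the reduction map
$D\to\overline{\mathbb{F}}_p^{\,d}$. Take these fibres as the $D_j$. This gives (1).

By \eqref{eq:close}, the operator $\Delta=g^*-\id$ maps $T$ into $p^2T$. For
$\varphi\in T$, $z\in D$ and integers $n\ge0$, expanding $(\id+\Delta)^n$ gives
\[
\varphi(g^n(z))=\sum_{i\ge0}n(n-1)\cdots(n-i+1)\,\frac{(\Delta^i\varphi)(z)}{i!} .
\]
Here $|(\Delta^i\varphi)(z)/i!|\le|p^{2i}/i!|\le|p|^i$, so the right side converges in
$\Cp\langle n\rangle$. By Strassmann's theorem, a nonzero element of this ring has
finitely many zeros in $\mathbb{Z}_p$. A regular function on $U_{\Cp}$ restricts on
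$D$ to a $\Cp$-linear combination of elements of $T$. Hence it vanishes at $g^n(z)$
either for all $n$ or for only finitely many $n$. So if a product of two regular
functions vanishes on $O_g(z)$, one of the factors does. That is, $O_g(z)$ has
irreducible Zariski closure.

This proves (2) when $\iota(x)\in D_j$. The properties in (2) are preserved by
$\Gal(\bk/K)$, so they hold on $D_j^{\ad}$.
\end{proof}

\begin{lemma}[cf.~\cite{Can}]\label{lem:cantat}
Let $g$ be a dominant rational self-map of a smooth projective variety $X$, defined
and \'etale on a dense open subset $V$. If infinitely many prime divisors
$Z_1,Z_2,\dots$ are totally invariant on $V$, then $\bk(X)^g\ne\bk$.
\end{lemma}

\begin{proof}
Let $E$ be the $\bk$-space of rational $1$-forms $\omega$ for which there are
$a_i\in\bk$, almost all zero, such that everywhere locally
\[
\omega=\sum_i a_i\frac{du_i}{u_i}+(\text{a regular form}),
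\]
with $u_i$ a local equation of $Z_i$. The form $\omega$ determines the $a_i$.
Conversely, given the $a_i$, the differences of the local sums form a \v{C}ech
cocycle, and $\omega$ exists if the class of this cocycle in $H^1(X,\Omega^1_X)$ is
zero. This imposes finitely many linear conditions on the $a_i$, so
$\dim_{\bk}E=\infty$.

Let $\omega\in E$. On $V$, the \'etale map $g$ pulls back a local equation of $Z_i$ to
a local equation of $Z_i$. So $g^*\omega-\omega$ is regular on $V$. Let $B$ be the sum
of the prime divisors contained in $X\setminus V$. At the generic point of a component
of $B$ the map $g$ is defined. There $g^*\omega-\omega$ is a regular form plus a
$\bk$-linear combination of forms $d\varphi/\varphi$, so it has at most a simple pole.
Thus $g^*-\id$ maps $E$ into the finite-dimensional space $H^0(X,\Omega^1_X(B))$, and
its kernel $E_0$ is infinite-dimensional.

Choose a maximal $\bk(X)$-linearly independent family $\omega_1,\dots,\omega_r$ in
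$E_0$; here $r\le\dim X$. Take $\omega\in E_0$ outside its $\bk$-span and write
$\omega=\sum\varphi_j\omega_j$ with $\varphi_j\in\bk(X)$. Some $\varphi_j$ is
non-constant, and applying $g^*$ shows that $g^*\varphi_j=\varphi_j$.
\end{proof}

\section{Proof of Theorem~\ref{thm:total} and Corollary~\ref{cor:pol}}

In this section $\trdeg\bk<\infty$. We first show that all preimages of an adelic
general point are adelic general.

\begin{lemma}\label{lem:fibre}
Let $g\colon V\to W$ be a finite \'etale morphism of smooth varieties, and
$A_0\subseteq V(\bk)$ a nonempty adelic open set. Then $g^{-1}(A_1)\subseteq A_0$ for
some nonempty adelic open set $A_1\subseteq W(\bk)$.
\end{lemma}

\begin{proof}
Let $e=\deg g$, and let $Y$ be a connected component of
\[
\{(v_1,\dots,v_e)\in V\times_W\dots\times_WV : v_i\ne v_j\text{ for }i\ne j\}.
\]
The map $\pi\colon Y\to W$ and the projections $\pi_1,\dots,\pi_e\colon Y\to V$ are
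finite and \'etale, hence surjective. The scheme $Y$ is smooth and connected, hence
irreducible. By \ref{A1} and \ref{A3}, the set $\bigcap_i\pi_i^{-1}(A_0)$ is adelic
open and nonempty. By \ref{A2}, so is its image $A_1$ under $\pi$. Since
$g^{-1}(\pi(y))=\{\pi_1(y),\dots,\pi_e(y)\}$ for all $y\in Y(\bk)$, we have
$g^{-1}(A_1)\subseteq A_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:total}]
Take $g=f^m$ and $A_0=D_1^{\ad}$ from Lemma~\ref{lem:padic}. Write $Z_y$ for the
Zariski closure of $O_g(y)$. If $y\in A_0$, then $Z_y=\{y\}\cup Z_{g(y)}$ is
irreducible and $Z_{g(y)}$ is nonempty. Hence
\begin{equation}\label{eq:return}
y\in Z_{g(y)}\qquad\text{for all }y\in A_0 .
\end{equation}
Choose smooth dense open sets $V,W\subseteq X$ such that $g$ restricts to a finite
\'etale morphism $V\to W$. Apply Lemma~\ref{lem:fibre} to $A_0\cap V(\bk)$ to obtain
$A_1$, and put $A=A_0\cap A_1$. This adelic open set is nonempty by \ref{A3}.

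Let $x\in A$ and $Z=Z_x$. Then $O_f(x)\subseteq U$ and $Z$ is irreducible. Since $g$
maps $O_g(x)$ into itself, it maps $Z$ into $Z$ wherever it is defined. It remains to
show that each irreducible component $Z'$ of the nonempty set $(g|_V)^{-1}(Z)$ lies in
$Z$.

As $V\to W$ is finite and \'etale, $Z'$ maps onto $Z\cap W$ and $\dim Z'=\dim Z$. Pick
$y\in Z'$ with $g(y)=x$. Then $y\in A_0$ because $x\in A_1$, so $y\in Z$ by
\eqref{eq:return}. Since $O_g(x)$ is dense in $Z$, there is $n\ge1$ such that $g^n(y)$
is a smooth point of $Z$. The map $g^n$ is \'etale near $y$ by
Lemma~\ref{lem:padic}(2). So, near $y$, the inverse image of $Z$ under $g^n$ is smooth
of dimension $\dim Z$; in particular it has just one irreducible component through
$y$. Near $y$ it contains both $Z$ and $Z'$, which are irreducible of dimension
$\dim Z$ and pass through $y$. Hence $Z$ and $Z'$ agree near $y$, and $Z'=Z\cap V$.
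\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pol}]
Apply Theorem~\ref{thm:total}, and let $Z$ be the closure of $O_g(x)$ for some
$x\in A$. The map $Z\cap V\to Z\cap W$ is a base change of $V\to W$, so
$\deg(g|_Z)=\deg g$.

If $g^*H\sim qH$ with $H$ ample and $q>1$, the projection formula gives
$\deg(g|_Z)=q^{\dim Z}$ and $\deg g=q^{\dim X}$. Hence $Z=X$. In the second case
$\deg g>\delta_g\ge1$, so $Z$ is not a point. If $Z$ were a curve, then
$g_*Z=(\deg g)Z$. By duality $\deg g$ would be an eigenvalue of $g^*$ on $\N^1(X)$,
contradicting $\deg g>\delta_g$. So again $Z=X$.
\end{proof}

\section{Dense orbits; Proofs of Theorem~\ref{thm:main} and
Proposition~\ref{prop:disjoint}}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Shrink $U$ so that it is smooth and affine. By \ref{A1} and \ref{A2}, the assertion
depends only on $U$ and its rational self-map induced by $f$. So we may replace $X$ by
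a smooth projective compactification of $U$.

Take $g=f^m$, $V$ and $A$ from Theorem~\ref{thm:total}. If $\varphi\in\bk(X)^g$, then
the polynomial $\prod_{i=0}^{m-1}(t-\varphi\circ f^i)$ has coefficients in
$\bk(X)^f=\bk$, so its root $\varphi$ is constant. Thus $\bk(X)^g=\bk$. In particular
$g\ne\id$, and by Lemma~\ref{lem:cantat} only finitely many irreducible curves are
totally invariant on $V$. Let $\Sigma\subsetneq X$ be a closed subset containing these
curves and the fixed points of $g$ in $V$.

The set $A\setminus\Sigma$ is adelic open and nonempty, by \ref{A1} and \ref{A3}. For
$x\in A\setminus\Sigma$ we have $O_f(x)\subseteq U$, and the closure of $O_g(x)$ is
irreducible, totally invariant on $V$, and not contained in $\Sigma$. So it is neither
a point nor a curve, and it equals $X$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:disjoint}]
Take $K$, $\iota$, $g=f^m$ and the $D_j$ from Lemma~\ref{lem:padic}. By \ref{A3} and
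\ref{A4}, the set $G$ meets every $D_j^{\ad}$. Since $G$ is stable under
$\Gal(\bk/K)$, there are points $x_j\in G$ with $\iota(x_j)\in D_j$. Their $g$-orbits
are pairwise disjoint by Lemma~\ref{lem:padic}(1).

Two orbits of a map meet exactly when they share a tail, so meeting is an equivalence
relation. Let $x\in G$. If $O_f(x_j)$ meets $O_f(x)$, then $O_g(x_j)$ meets
$O_g(f^r(x))$ for some $0\le r<m$. For each $r$ this happens for at most one $j$.
Hence each equivalence class of $f$-orbits contains $O_f(x_j)$ for at most $m$ indices
$j$. So infinitely many classes occur, and we choose one orbit $O_f(x_j)$ in each.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The triple $(X,f,U)$ is the base change of a triple $(X_0,f_0,U_0)$ over an
algebraically closed subfield $\bk_0\subseteq\bk$ with $\trdeg\bk_0<\infty$. A
non-constant $f_0$-invariant function would remain so over $\bk$, hence
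$\bk_0(X_0)^{f_0}=\bk_0$. Part (1) and Proposition~\ref{prop:disjoint} give infinitely
many pairwise disjoint orbits in $U_0(\bk_0)$ which are Zariski-dense in $X_0$. A
dense set of $\bk_0$-points stays dense after extending the ground field, so these
orbits are Zariski-dense in $X$.
\end{proof}

\begin{remark}\label{rem:structure}
The list of nine cases in \cite[Theorem 1.1]{JXZ}, read literally, omits the following
example. Let $C$ be an elliptic curve and $L\in\Pic^0C$ a non-torsion class. The ruled
surface $P=\mathbb{P}(\mathcal{O}_C\oplus L)$ compactifies the corresponding extension
of $C$ by $\mathbb{G}_m$, with boundary sections $S_0$ and $S_\infty$. The
multiplication maps $[2]$ and $[-1]$ extend to $P$. The involution $[-1]$ exchanges
$S_0$ and $S_\infty$, so it has finitely many fixed points. Let
$\nu\colon P\to X=P/[-1]$ be the quotient, and let $f\colon X\to X$ be induced by
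$[2]$.

The space $\N^1(X)\cong\N^1(P)$ is spanned by $S_0$ and a fibre $F$. Both are nef of
square zero, and
\[
[2]^*S_0=2S_0,\qquad [2]^*F\equiv4F,\qquad \nu^*K_X\equiv-2S_0 .
\]
So the minimal model program of $X$ consists of the single contraction
$X\to C/[-1]\cong\mathbb{P}^1$, which excludes cases (2), (3), (8) and (9). No iterate
of $f$ is quasi-\'etale or polarized, and $-K_X$ is not big; this excludes (1), (5),
(6) and (7). In case (4) there would be a finite morphism
$P\to\mathbb{P}^1\times\mathbb{P}^1$. One of its two components would contract $S_0$.
As $S_0^2=0$, this curve would be a connected component of a fibre, and its normal
bundle $L^{\pm1}$ would be torsion, a contradiction.

Since $f$ lifts to the ruled surface $P$, the example is consistent with
\cite[Corollary 1.3]{JXZ}, which is the form of the classification applied there to
dense orbits.
\end{remark}

\begin{thebibliography}{BGT15}

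\bibitem[Ame]{Ame}
E.~Amerik, \emph{Existence of non-preperiodic algebraic points for a rational self-map
of infinite order}, Math. Res. Lett. \textbf{18} (2011), 251--256.

\bibitem[ABR]{ABR}
E.~Amerik, F.~Bogomolov and M.~Rovinsky, \emph{Remarks on endomorphisms and rational
points}, Compos. Math. \textbf{147} (2011), 1819--1842.

\bibitem[AC]{AC}
E.~Amerik and F.~Campana, \emph{Fibrations m\'eromorphes sur certaines vari\'et\'es
\`a fibr\'e canonique trivial}, Pure Appl. Math. Q. \textbf{4} (2008), 509--545.

\bibitem[BGT10]{BGT10}
J.~P. Bell, D.~Ghioca and T.~J. Tucker, \emph{The dynamical Mordell--Lang problem for
\'etale maps}, Amer. J. Math. \textbf{132} (2010), 1655--1675.

\bibitem[BGT15]{BGT15}
J.~P. Bell, D.~Ghioca and T.~J. Tucker, \emph{Applications of $p$-adic analysis for
bounding periods for subvarieties under \'etale maps}, Int. Math. Res. Not. (2015),
3576--3597.

\bibitem[BMT]{BMT}
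J.~Bell, R.~Moosa and A.~Topaz, \emph{Invariant hypersurfaces}, arXiv:1812.08346.

\bibitem[Can]{Can}
S.~Cantat, \emph{Invariant hypersurfaces in holomorphic dynamics}, Math. Res. Lett.
\textbf{17} (2010), 833--841.

\bibitem[Cas]{Cas}
J.~W.~S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc.
\textbf{14} (1976), 193--198.

\bibitem[JXZ]{JXZ}
J.~Jia, J.~Xie and D.-Q. Zhang, \emph{Surjective endomorphisms of projective surfaces:
the existence of infinitely many dense orbits}, arXiv:2005.03628.

\bibitem[MX]{MX}
Y.~Matsuzawa and J.~Xie, \emph{Arithmetic degree and its application to Zariski dense
orbit conjecture}, arXiv:2409.06160.

\bibitem[MS]{MS}
A.~Medvedev and T.~Scanlon, \emph{Invariant varieties for polynomial dynamical
systems}, Ann. of Math. (2) \textbf{179} (2014), 81--177.

\bibitem[Poo]{Poo}
B.~Poonen, \emph{$p$-adic interpolation of iterates}, Bull. Lond. Math. Soc.
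\textbf{46} (2014), 525--527.

\bibitem[Var]{Var}
Y.~Varshavsky, \emph{Intersection of a correspondence with a graph of Frobenius},
J. Algebraic Geom. \textbf{27} (2018), 1--20; arXiv:1405.6381.

\bibitem[Xie]{Xie}
J.~Xie, \emph{The existence of Zariski dense orbits for endomorphisms of projective
surfaces}, with an appendix in collaboration with T.~Tucker, J. Amer. Math. Soc.,
doi:10.1090/jams/1004; arXiv:1905.07021.

\bibitem[Xu]{Xu}
Z.~Xu, \emph{Potential density for hyper-K\"ahler fourfolds}, arXiv:2612.42794.

\bibitem[Zha]{Zha}
S.-W. Zhang, \emph{Distributions in algebraic dynamics}, Surv. Differ. Geom.
\textbf{10}, Int. Press, 2006, 381--430.

\end{thebibliography}

\end{document}
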